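\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\vp}{\varphi}
\newcommand{\de}{\partial}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Non-radial smooth self-similar implosions]
{Non-radial smooth self-similar implosions\\ for the isentropic Euler equations}
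\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider self-similar implosions of an isentropic gas, that is, flows whose density becomes infinite at one point in finite time. In every dimension $d\ge2$, and for a dense set of adiabatic exponents $\g\in(1,1+2/d)$, we construct implosions whose profile is $C^\infty$, irrotational, of positive density, and not radially symmetric. They bifurcate from curves of smooth radial profiles. The proof combines a study of the linearized equation in the complex domain with a degree argument for a quasilinear equation that changes type on the sonic surface.
\end{abstract}

\maketitle

\section{Introduction and main result}

Let $d\ge 2$ and $\g>1$. The density $\rho>0$ and the velocity $\bu$ of an isentropic gas in $\R^d$ satisfy
\begin{equation}\label{euler}
\de_t\rho+\operatorname{div}(\rho\bu)=0,\qquad
\rho(\de_t\bu+\bu\cdot\nabla\bu)+\tfrac1\g\nabla\rho^\g=0 .
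\end{equation}
Put $\ell=2/(\g-1)$. An irrotational self-similar implosion with speed $r\in(1,2)$ is a solution for $t<0$ of the form
\begin{equation}\label{ansatz}
\bu=(r|t|)^{\frac1r-1}\bigl(\nabla\psi(y)-y\bigr),\qquad
\rho=\bigl((r|t|)^{\frac1r-1}c(y)\bigr)^\ell,\qquad y=\frac{\bx}{(r|t|)^{1/r}} .
\end{equation}
Bernoulli's law expresses the rescaled sound speed $c$ through the \emph{profile} $\psi$:
\begin{equation}\label{bern}
\ell c^2=2(2-r)\psi+(r-1)|y|^2-|\nabla\psi|^2 .
\end{equation}
With $m=d-\ell(r-1)$, conservation of mass reads $\operatorname{div}(c^\ell\nabla\psi)=mc^\ell$, that is,
\begin{equation}\label{prof}
\cE_{\g,r}(\psi):=c^2(\Delta\psi-m)-\nabla^2\psi(\nabla\psi,\nabla\psi)+(2-r)|\nabla\psi|^2+(r-1)\,y\cdot\nabla\psi=0 .
\end{equation}
This equation is elliptic where $|\nabla\psi|<c$ and hyperbolic where $|\nabla\psi|>c$. It is invariant under $O(d)$ and under the scaling $\psi\mapsto\lambda^{-2}\psi(\lambda\,\cdot)$.

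Radial self-similar flows have been studied by phase plane methods since Guderley \cite{Gu}. Typically they have only finite regularity on the sonic sphere $|\nabla\psi|=c$. Merle, Rapha\"el, Rodnianski, and Szeftel \cite{MRRS1} discovered $C^\infty$ radial profiles for a sequence of speeds, under a non-vanishing condition on $\g$, and used them in \cite{MRRS2} to produce singularities for the compressible Navier--Stokes equations. For $d=3$, Buckmaster, Cao-Labora, and G\'omez-Serrano \cite{BCG} obtained smooth radial profiles for every $\g>1$; see also \cite{SWWZ} for $\g=5/3$.

All these constructions need radial symmetry, which turns \eqref{prof} into an ordinary differential equation. They leave open whether a smooth self-similar implosion at a point must be radial. We show that it need not be.

\begin{theorem}\label{main}
Let $d\ge2$. There is a dense set of exponents $\g\in(1,1+2/d)$ for which there exist $r\in(1,2)$ and $\psi\in C^\infty(\R^d)$ with the following properties.
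\begin{itemize}
\item[(i)] The function $\psi$ solves \eqref{prof}, with $c>0$ in $\R^d$.
\item[(ii)] The solution \eqref{ansatz} of \eqref{euler} extends smoothly to $((-\infty,0]\times\R^d)\setminus\{(0,0)\}$. At the time of implosion,
$$
\rho(0,\bx)=|\bx|^{-\ell(r-1)}\rho_*(\bx/|\bx|),\qquad \bu(0,\bx)=|\bx|^{1-r}\bu_*(\bx/|\bx|),
$$
where $\rho_*>0$ and $\bu_*$ are smooth on $S^{d-1}$.
\item[(iii)] The velocity potential $\psi-|y|^2/2$ is not radially symmetric about any point.
\end{itemize}
\end{theorem}

For $d=3$ the range is $1<\g<5/3$. The profiles are close to radial ones, and $\g$ is the bifurcation parameter. For this reason the proof does not reach a prescribed exponent such as $7/5$. For $d=2$ the profiles have a finite symmetry group, while for $d\ge3$ we do not exclude a continuous group of symmetries smaller than $O(d)$.

To our knowledge these are the first smooth non-radial profiles for \eqref{euler}, apart from radial profiles of fewer variables, which are singular along a whole subspace. The closest earlier result is due to Cao-Labora, G\'omez-Serrano, Shi, and Staffilani \cite{CGSS}. They construct implosions from non-radial data, but after rescaling their solutions converge to a radial profile. The flows with vorticity blow-up of \cite{CCSV} are also built on a radial profile, and the smooth non-isentropic profiles of Chen, Shkoller, and Vicol \cite{CSV} are radial too. Instabilities of the smooth isentropic profiles within radial symmetry are studied in \cite{Bi,CRS}.

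We now explain the proof. The trivial branch is a curve of smooth radial profiles, parametrized by $\g$, with $r$ close to the critical speed of \cite{MRRS1}. In this regime the sonic point is a node at a small distance $2\e$ from a saddle. Since we need whole curves of profiles, and control of them in the complex domain, we give our own construction. It compares the profile with the separatrix of the saddle, continued around the node. This point of view comes from the theory of unfolded saddle-nodes \cite{Gl,RT}. The role of a divergent center manifold in the implosion problem is explained in \cite{MRRS1,KS}.

The linearized equation has a smooth solution of angular degree $j$ exactly when a Wronskian $b_j(\g)$ vanishes. The main step is a formula for $b_j$ as the sum of two terms, given in Lemma~\ref{formula}. One is a residue, of fixed sign and of polynomial size in $1/\e$. The other oscillates with $\g$, and is exponentially large when $j$ is a small multiple of $1/\e$. The second term makes some $b_j$ change sign. The first is needed to prove that no $b_j$ vanishes identically, without which the degree argument would fail.

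The remaining difficulty is that \eqref{prof} is quasilinear, while its linearization gains only one derivative. The usual bifurcation theorems therefore do not apply. We reduce the problem to finite dimensions by an iteration based on a red-shift estimate, in the spirit of \cite{DR,Va,Wa}. The leading constant of this estimate is uniform in the number of derivatives, and this yields $C^\infty$ solutions. We conclude with Krasnosel'ski\u{\i}'s change of index argument \cite{Kr}.

In Section~\ref{s2} we compute the linearized operator and state the properties of the radial branch. In Section~\ref{s3} we deduce Theorem~\ref{main}. The branch is constructed in Section~\ref{s4}, the functions $b_j$ are studied in Section~\ref{s5}, and the reduction is carried out in Section~\ref{s6}.

\section{The profile equation near radial solutions}\label{s2}

\subsection{The phase plane}
For a radial profile we write
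$$
R=|y|=e^s,\qquad V=\psi'(R)/R,\qquad Z=c^2/R^2,\qquad D=Z-V^2 .
$$
Conservation of mass and the derivative of \eqref{bern} give
$$
V_s+\frac{\ell V}{2Z}Z_s=m-(d+\ell)V,\qquad VV_s+\frac\ell2Z_s=(1-V)(V+r-1)-\ell Z .
$$
Set $Q(V)=(d-1)V^2-(m+r-2)V+r-1$ and $N=m+2-r$, so that
\begin{equation}\label{NQ}
N-Q'(V)=2\bigl(m-(d-1)V\bigr).
\end{equation}
Solving for the derivatives, we obtain
\begin{equation}\label{plane}
DV_s=D(m-dV)-VQ,\qquad DZ_s=\tfrac2\ell Z(Q-\ell D).
\end{equation}
Conversely, $\psi$ is recovered from $2(2-r)\psi=R^2(\ell Z+V^2-r+1)$. We denote by $\cX$ the planar vector field given by the right-hand sides of \eqref{plane}. Its zeros with $Z>0$ satisfy either $D=Q=0$ or $V=m/(d+\ell)$.

Near the sonic line $D=0$ we use the variable $Y=D/Q$. Then $Z=V^2+QY$, $V_s=p$ and $D_s=g/Y$, where
\begin{equation}\label{pg}
p=m-dV-\frac VY,\qquad w=pY,\qquad g=\tfrac2\ell Z+2V^2-2Y\bigl(Z+V(m-dV)\bigr).
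\end{equation}
Hence the orbits solve
\begin{equation}\label{orbit}
w\,\frac{d(QY)}{dV}=g .
\end{equation}

The origin is a regular singular point of the radial equation. Up to scaling there is a unique smooth local solution with $c(0)>0$ (see \cite{MRRS1}). It is given by a convergent series in $R^2$ and is analytic in $(\g,r)$. We call its orbit the \emph{regular orbit}. If $c(0)=1$, then \eqref{plane} gives
\begin{equation}\label{origin}
V=\frac md-\frac{m\,Q(m/d)}{d(d+2)}R^2+O(R^4).
\end{equation}

Suppose that the regular orbit ends at a node of $\cX$ whose ratio of eigenvalues is not an integer. By Poincar\'e's linearization theorem, exactly one $C^\infty$ invariant curve passes through the node in the slow direction, and this curve is analytic, also in the parameters. When the regular orbit is close to this curve, we denote by $\cC(\g,r)$ their signed distance along a fixed transversal near the node.

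\begin{proposition}\label{branch}
Every open subinterval of $(1,1+2/d)$ contains an interval $I$ on which there are an analytic function $r(\g)\in(1,2)$ and an analytic family of smooth radial solutions $\psi_\g$ of $\cE_{\g,r(\g)}(\psi_\g)=0$ in $\R^d$, with $c>0$, such that:
\begin{itemize}
\item[(a)] $D,V,Y>0$ for $R<1$, $D_s<0$ at $R=1$, $D<0$ for $R>1$, and $(V,Z)\to(1,0)$ as $R\to\infty$.
\item[(b)] At $R=1$ the orbit crosses a node of $\cX$ in the slow direction, with $V_s\ne0$. The eigenvalues are $D_s$ and $(k+1)D_s$, where $k=-NV/D_s-2$ is larger than $3$ and is not an integer.
\item[(c)] Near each point of the graph of $r(\cdot)$, one of the functions $\pm\cC(\g,r)$ has the sign of $r-r(\g)$.
\end{itemize}
\end{proposition}

\subsection{The linearized operator}
Let $P_\g$ be the linearization of $\cE_{\g,r(\g)}$ at $\psi_\g$. Let $\cH_j$ be the space of spherical harmonics of degree $j$, and let $L=j(j+d-2)$. Since $\Delta\psi_\g-m=-V/Y$, differentiating \eqref{bern} and \eqref{prof} gives, for $\cY\in\cH_j$ and $\vp=\vp(R)$,
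\begin{equation}\label{lin}
P_\g(\vp\cY)=\Bigl\{D\vp_{ss}+\beta\vp_s-\Bigl(LZ+\frac{2(2-r)V}{\ell Y}\Bigr)\vp\Bigr\}\cY,
\end{equation}
where
\begin{equation}\label{beta}
\begin{aligned}
\beta&=(d-2)Z-V^2-2Vp+\frac{2V^2}{\ell Y}+2(2-r)V+r-1\\
&=NV+\frac gY+\Bigl(dY+1-\frac2\ell\Bigr)Q .
\end{aligned}
\end{equation}
The indicial exponents at $R=1$ are $0$ and $k+2$. Let $\vp_j^a$ be the solution of the homogeneous equation which is analytic at $R=1$, with $\vp^a_j(1)=1$. By (a) and the maximum principle, the solution which behaves like $R^j$ at the origin is positive and increasing on $(0,1]$. We call it $\vp_j$ and normalize it by $\vp_j(1)=1$. We define the analytic functions
$$
b_j(\g)=\bigl(\vp_j'\vp_j^a-\vp_j(\vp^a_j)'\bigr)\big|_{R=1/2}.
$$
Scaling provides the smooth solution $2\psi_\g-R\psi_\g'$, so $b_0\equiv0$.

\begin{proposition}\label{modes}
The branch in Proposition~\ref{branch} can be chosen so that:
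\begin{itemize}
\item[(a)] there is $j_0$ such that $b_j$ has no zero for $j>j_0$;
\item[(b)] no $b_j$ with $j\ge1$ vanishes identically;
\item[(c)] some $b_j$ with $j\ge2$ changes sign.
\end{itemize}
\end{proposition}

We fix a smooth function $f=f(R)\ge0$, $f\not\equiv0$, supported in $(1/4,1/2)$.

\begin{lemma}\label{green}
Let $\Omega$ be a ball of radius larger than $1$ centered at $0$, and let $\sigma>k+3$. Let $0\ne\cY\in\cH_j$ and $\alpha\in\R$, and suppose that $\vp\cY\in H^\sigma(\Omega)$ solves $P_\g(\vp\cY)=\alpha f\cY$. Then
$$\alpha=-\omega_j(\g)\,b_j(\g)\,\vp(1),$$
with $\omega_j(\g)>0$ independent of $\vp$. If $\vp(1)=0$, then $\vp\equiv0$.
\end{lemma}

\begin{proof}
For $R\le1/4$, $\vp$ is a multiple of $\vp_j$. A term $|R-1|^{k+2}$ on either side of $R=1$ is incompatible with $H^\sigma$ regularity, so $\vp=\vp(1)\vp_j^a$ for $R\ge1/2$. The formula is Lagrange's identity for $\vp$ and $\vp_j$ on $[1/4,1/2]$, where $f\vp_j\ge0$. The last claim follows from it and from uniqueness for the ordinary differential equation.
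\end{proof}

\section{The reduced problem and proof of Theorem~\ref{main}}\label{s3}

We take a branch as in Proposition~\ref{modes}, a point $\g_1$ at which some $b_j$ with $j\ge2$ changes sign, and we put $r_1=r(\g_1)$. Let
$$
\cH_+=\cH_1\oplus\dots\oplus\cH_{j_0},\qquad \cH=\cH_0\oplus\cH_+,
$$
and let $\Pi u$ be the orthogonal projection of $u|_{R=1}$ onto $\cH$. On the ball $\Omega=\{R<1+\kappa\}$ we consider the problem
\begin{equation}\label{reduced}
\cE_{\g,r}(\psi_\g+u)=f\alpha,\qquad \Pi u=\xi,
\end{equation}
where $\xi\in\cH_+$ is given and the unknowns are $u$ and $\alpha=(\alpha_0,\alpha_+)\in\cH$. We write $\|\cdot\|_\sigma$ for a rotation invariant norm of $H^\sigma(\Omega)$. The next result is proved in Section~\ref{s6}.

\begin{proposition}\label{reduction}
There is $\kappa>0$ such that, for every large integer $\sigma$, there are $\delta>0$ and a neighborhood of $(\g_1,r_1,0)$ in which the following holds. For each $(\g,r,\xi)$, problem \eqref{reduced} has a unique solution with $\|u\|_{\sigma+1}\le\delta$. Moreover, $u\in C^\infty(\overline\Omega)$, and $(u,\alpha)$ is a Lipschitz function of $(\g,r,\xi)$ with values in $H^\sigma(\Omega)\times\cH$.
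\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main}]
We fix a large $\sigma$. By uniqueness, $(u,\alpha)$ is $O(d)$-equivariant in $\xi$ and vanishes at $(\g,r(\g),0)$. In particular, for $\xi=0$ the function $u$ is radial and $\alpha_+=0$.

\emph{Step 1: one of $\pm\alpha_0(\g,r,0)$ has the sign of $r-r(\g)$.}
Consider the radial solution of $\cE_{\g,r}(\psi)=\alpha_0f$ which is smooth at the origin, with $\alpha_0$ small and $\psi(0)$ prescribed near $\psi_{\g_1}(0)$. For $R\ge1/2$ it follows an orbit of $\cX$. Let $\widetilde\cC(\g,r,\alpha_0,\psi(0))$ be the signed distance from this orbit to the analytic curve. By scaling, $\widetilde\cC=\cC(\g,r)$ if $\alpha_0=0$.

We claim that $\de_{\alpha_0}\widetilde\cC\neq0$ at the base point. Otherwise, the variation of $(V,Z)$ would be tangent to the orbit for $R\ge1/2$, so that $\vp=\de_{\alpha_0}\psi$ would be a multiple of $2\psi_{\g_1}-R\psi_{\g_1}'$ there. Then $\vp$ would extend to a smooth solution of $P_{\g_1}\vp=f$. This contradicts Lemma~\ref{green}, because $b_0=0$.

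For $\xi=0$, the function $\psi_\g+u$ is smooth and $C^3$-close to $\psi_{\g_1}$. It thus crosses the node along the analytic curve, and $\widetilde\cC=0$ for it. By the mean value theorem, $\cC(\g,r)$ equals $\alpha_0$ times a factor of fixed sign. We conclude by Proposition~\ref{branch}(c).

\emph{Step 2: the non-radial directions.}
Let $M(\g)$ act on $\cH_j\subset\cH_+$ as multiplication by $-\omega_jb_j$. For fixed $\g$ we have
\begin{equation}\label{diff}
\alpha_+(\g,r,\xi)=M(\g)\xi+o(|\xi|)\qquad\text{as }(r,\xi)\to(r(\g),0).
\end{equation}
Indeed, the quotients $((u,\alpha)(\g,r,\xi)-(u,\alpha)(\g,r,0))/|\xi|$ are bounded in $H^\sigma\times\cH$. Any weak limit $(u',\alpha')$, along a sequence with $\xi/|\xi|\to\xi'$, solves $P_\g u'=f\alpha'$ and $\Pi u'=\xi'$. Lemma~\ref{green} gives $\alpha'_+=M(\g)\xi'$.

\emph{Step 3: change of degree.}
By Proposition~\ref{modes}(b) and analyticity, $M(\g)$ is invertible for $\g\ne\g_1$ close to $\g_1$. Let $j\geq 2$ be the largest index for which $b_j$ changes sign at $\g_1$. Consider the groups $O(2)\times O(d-2)$ and $\mathbb D_j\times O(d-2)$, where $\mathbb D_j$ is dihedral of order $2j$. They have the same invariant harmonics in degrees less than $j$. In degree $j$ the second group has exactly one more, namely $\Re(y_1+iy_2)^j$. Hence, for one of these two groups $G$, the determinant of $M(\g)$ on the space $\cH_+^G$ of invariant elements changes sign at $\g_1$.

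We now regard $\alpha(\g,\cdot,\cdot)$ as a map from a small ball of $\R\times\cH^G_+$, centered at $(r_1,0)$, into $\R\times\cH_+^G$. Suppose that, for $\g$ near $\g_1$, it has no zero with $\xi\ne0$ in the closed ball. By Step~1 its only zero is $(r(\g),0)$, so its Brouwer degree does not depend on $\g$. On the other hand, for $\g\ne\g_1$, \eqref{diff} shows that the homotopy
$$
\bigl(\alpha_0(\g,r,\lambda\xi),\ \lambda\alpha_+(\g,r,\xi)+(1-\lambda)M(\g)\xi\bigr),\qquad 0\le\lambda\le1,
$$
has no other zero near $(r(\g),0)$. The degree is therefore a fixed sign times the sign of $\det M(\g)|_{\cH^G_+}$, which is a contradiction.

Consequently $\alpha$ has a sequence of zeros $(\g,r,\xi)\to(\g_1,r_1,0)$ with $\xi\ne0$. They give smooth, $G$-invariant, non-radial solutions of \eqref{prof} in $\overline\Omega$, which converge to $\psi_{\g_1}$ in $H^\sigma$.

\emph{Step 4: extension to $\R^d$.}
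Write $\psi=R^2/2+R^{2-r}\Psi(z,\theta)$, with $z=R^{-r}$ and $\theta\in S^{d-1}$. The velocity potential of \eqref{ansatz} is $\phi=|\bx|^{2-r}\Psi(-rt/|\bx|^r,\theta)$, and \eqref{prof} is equivalent to
$$
\phi_{tt}+2\nabla\phi\cdot\nabla\phi_t+\nabla^2\phi(\nabla\phi,\nabla\phi)=\rho^{\g-1}\Delta\phi,\qquad
\rho^{\g-1}=(1-\g)\bigl(\phi_t+\tfrac12|\nabla\phi|^2\bigr).
$$
Evaluated at $|\bx|=1$, this is a quasilinear equation for $\Psi$ whose coefficients are smooth functions of $(z,\theta,\Psi,\de\Psi,\g,r)$, also at $z=0$. It is a wave equation with time variable $z$ as long as $\rho>0$ and the level sets of $z$ are spacelike. For the radial profile these conditions read $Z/z^2>0$ and $D<0$.

In the variables $(V-1,\sqrt Z)$, system \eqref{plane} is analytic near $0$, with linear part $-r\,\mathrm{Id}$. Hence $(V-1)/z$ and $\sqrt Z/z$ are smooth up to $z=0$. The second has a positive limit, since $(\log\sqrt Z)_s=-r+O(z)$. Thus $\psi_{\g_1}$ gives a smooth solution of a strictly hyperbolic equation on the compact set $[0,z_0]\times S^{d-1}$, where $z_0=(1+\kappa/2)^{-r_1}$.

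We use Cauchy stability for quasilinear wave equations \cite{Ka}: smooth data which are close, in a fixed high Sobolev norm, to those of a smooth solution on a compact time interval give, for nearby parameters, a smooth and $C^2$-close solution on the same interval. Applied to the data at $z=z_0$ of the solutions from Step~3, this extends them to $z\in[0,z_0]$ with $\rho>0$. We obtain (i) and (ii).

Finally, suppose that $\psi-|y|^2/2$ is radial about a point $y_0$. Then $y_0\neq0$. As $G$ fixes no nonzero vector, the function is radial about a second point. It is then constant, which is absurd. This proves (iii). The exponents obtained are dense because $I$ lies in an arbitrary subinterval of $(1,1+2/d)$.
\end{proof}

\section{Curves of smooth radial profiles}\label{s4}

Here we prove Proposition~\ref{branch}. Note that $\g<1+2/d$ means $\ell>d$.

\subsection{The critical speed}
Let $V_*=1/(1+\sqrt\ell)$ and $r_*=1+(d-1)V_*^2<2$. For $r=r_*$, the polynomial $Q$ has the double root $V_*$. For $r\le r_*$ close to $r_*$ we write
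$$
Q=(d-1)A,\qquad A=x^2-\e^2,\qquad x=\frac{m+r-2}{2(d-1)}-V .
$$
We use $(\g,\e)$ as parameters; $r$ is analytic in $(\g,\e^2)$ and decreasing in $\e^2$. At $\e=0$, using $\ell=(1-V_*)^2/V_*^2$, we find
\begin{equation}\label{values}
\begin{gathered}
m-dV_*=(1-V_*)(1+(d-1)V_*)>0,\qquad N=2+2(d-1)V_*(1-V_*),\\
m-(d+\ell)V_*=V_*(1-V_*)(d-\ell)<0 .
\end{gathered}
\end{equation}
Equation \eqref{orbit} becomes
\begin{equation}\label{F}
A\,\frac{dY}{dx}=F(x,Y):=\varpi\,(g-wQ'Y),\qquad \varpi=-\frac1{(d-1)w}.
\end{equation}
At $x=\e=0$ we have $g=NV_*(Y_*-Y)$, where $Y_*=2(\ell+1)V_*/(\ell N)$. A star will denote values at $x=\e=0$, $Y=Y_*$. Then
$$
p_*=\frac{m-(d+\ell)V_*}{\ell+1}<0,\qquad F_*=0,\qquad B:=-(F_Y)_*=\varpi_*NV_*>0 .
$$

\begin{lemma}\label{limit}
For $\e=0$, the regular orbit stays in $\{V_*<V<m/d,\ D>0\}$, and $(V,Y)\to(V_*,Y_*)$ along it.
\end{lemma}

\begin{proof}
The orbit starts in this region by \eqref{origin}. The field $\cX$ points inward on its three sides; on $D=0$ this follows from $\cX D=2(1+1/\ell)V^2Q$. Moreover $\cX Z<0$ for large $Z$. By \eqref{values}, the only zero of $\cX$ in the closure is the corner $V=V_*$, $D=0$. By the Poincar\'e--Bendixson theorem, the orbit accumulates at this corner.

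There the eigenvalues are $0$ and $-NV_*$. A center manifold is $D=Y_*Q+O(|V-V_*|^3)$, and on it $\cX V=w_*Q+O(|V-V_*|^3)$ with $w_*<0$. The strong stable manifold is tangent to $(m-dV_*,-NV_*)$ in the coordinates $(V,D)$. So, near the corner, our region lies on the attracting side of this manifold. The orbit therefore converges, exponentially shadowing an orbit on the center manifold, which itself converges only algebraically. Hence $D/Q\to Y_*$.
\end{proof}

The next lemma uses polynomial dependence on a parameter, an idea due to Il'yashenko \cite{Il}; see also \cite{PM}.

\begin{lemma}\label{div}
For a dense set of $\g\in(1,1+2/d)$, equation \eqref{F} with $\e=0$ has no solution which is holomorphic near $x=0$ and has $Y(0)=Y_*$.
\end{lemma}

\begin{proof}
At $\e=0$ all constants are rational functions of $V_*$. Put $Y=Y_*U$ and $V=V_*+\varkappa\zeta$, with $\varkappa=N/((d-1)Y_*)$. By \eqref{NQ}, equation \eqref{orbit} becomes
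$$
\bigl(NY_*U(m-dV)-NV\bigr)(\zeta^2U)'
=\frac{2(\ell+1)}{\ell}V^2-NY_*VU+2NV\zeta U+\frac2\ell N\varkappa\zeta^2U-\frac{2N^2\zeta^2U^2}{d-1}.
$$
Since $NY_*=2(1+1/\ell)V_*$, this has the form $U-1=\zeta\,\mathcal P(\zeta,U,\zeta U')$, where $\mathcal P$ is a polynomial with coefficients rational in $V_*$. These coefficients are regular at the unphysical value $V_*=V_\circ>1$ where $N=0$. Let $\sum U_n\zeta^n$ be the formal solution. If $\mathsf d(V_*)$ is the least common denominator of the coefficients, then by induction $\mathsf d^nU_n$ is a polynomial in $V_*$ of degree $O(n)$.

At $V_\circ$ we have $\varkappa=0$ and $m-dV_*=-V_*$, and the equation reduces to $U-1=U(\zeta^2U)'$. All $U_n$ are then positive and $U_n\ge(n+1)U_{n-1}$, so the series diverges.

Suppose that it converged for all $V_*$ in an interval. By Baire's theorem, $|U_n|\le C^n$ uniformly on a subinterval. Chebyshev's inequality on the growth of polynomials outside an interval would then give a geometric bound at $V_\circ$, a contradiction.
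\end{proof}

From now on $\g_0$ is an exponent given by Lemma~\ref{div}, and $(\g,\e)$ is close to $(\g_0,0)$. We work in a small complex neighborhood of $(0,Y_*)$, in which $|F_Y+B|\le B/100$.

\subsection{The separatrix of the saddle}
For $\e>0$, the point $x=-\e$ corresponds to a node of $\cX$ and $x=\e$ to a saddle. We set
$$
x=-\e\coth(\e\tau)\quad(x=-1/\tau\text{ if }\e=0),\qquad\text{so that}\qquad \frac{d}{d\tau}=A\frac d{dx}.
$$
For a large constant $T$, let
$$
S=\{\tau:\ 0\le\Im\tau\le\pi/(2\e),\ \ |\Re\tau|+\Im\tau\ge T\}.
$$
This set corresponds to a neighborhood of $0$ in $\{\Im x\ge0\}$, without the points $\pm\e$. The half-lines $\tau\ge T$ and $\tau\le-T$ correspond to $x<-\e$ and $x>\e$, and the upper edge to $-\e<x<\e$. The node is at $\Re\tau=+\infty$ and the saddle at $\Re\tau=-\infty$. On $S$, the quantities $\e+|x|$ and $\e+1/|\tau|$ are comparable.

Every point of $S$ can be reached from $\Re\tau=-\infty$ by a path in $S$ with slope at most $1$ in absolute value. Integrating along such paths, the map
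$$
Y\mapsto Y_*+\int_{-\infty}^\tau e^{-B(\tau-\tau')}\bigl\{F(x,Y)+B(Y-Y_*)\bigr\}\,d\tau'
$$
is a contraction on holomorphic functions, for the supremum norm with weight $\e+1/|\tau|$. Its fixed point $Y_+$ solves \eqref{F} and satisfies
\begin{equation}\label{Yplus}
Y_+=Y_*+O(\e+|x|)\qquad\text{on }S.
\end{equation}
By uniqueness, $Y_+$ is real for $\tau\le-T$ and on the upper edge. For $\e>0$, Schwarz reflection shows that it is holomorphic at $x=\e$, so it is a separatrix of the saddle.

At $(\g_0,0)$, the value $Y_+(T)$ is not real. Otherwise $Y_+$ would be real for all $\tau\geq T$. It would then extend by reflection to a bounded holomorphic solution in a punctured disc around $x=0$, contrary to Lemma~\ref{div}.

\subsection{Proof of Proposition~\ref{branch}}
By Lemma~\ref{limit} and continuous dependence, if $T$ is large and $(\g,\e)$ is close to $(\g_0,0)$, the regular orbit reaches $\tau=T$ with $Y$ close to $Y_*$, and $D,V,Q>0$ up to that point. Let $\bar Y$ be the corresponding real solution of \eqref{F}, and put $\eta=Y_+-\bar Y$. For $\tau\ge T$,
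\begin{equation}\label{eta}
\frac{d\eta}{d\tau}=\bigl(F_Y(x,\bar Y)+O(|\eta|)\bigr)\eta,\qquad
C^{-1}e^{-1.01B\tau}\le|\eta|\le Ce^{-0.99B\tau}.
\end{equation}
Thus $\Theta=\lim_{\tau\to\infty}\arg\eta$ exists and is continuous in $(\g,\e)$ for $\e\ge0$. Since $\Im\eta$ solves a real equation of the same form, $\sin\Theta\ne0$.

The construction of $Y_+$ along the fixed polygon through $-\infty,-T,iT,T,+\infty$ remains valid for complex $\g$ and small $\e$ with $|\arg\e|\le\pi/4$. The same is true along the conjugate polygon. So $\Theta=\lim\frac1{2i}\log(\eta/\bar\eta)$ has a bounded holomorphic extension, and Cauchy's estimate gives $\de_\e\Theta=O(1/\e)$.

For $\e>0$, let $k=-F_Y/(2\e)$, evaluated at the node. Then $k=B/(2\e)+O(1)$ and $\de_\e k=-(1+o(1))B/(2\e^2)$. Hence there is a compact interval $I$ around $\g_0$ such that, for every large integer $n$, the equation
\begin{equation}\label{quant}
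\pi k-\Theta=(2n+1)\pi
\end{equation}
defines an analytic function $\e=\e_n(\g)$ on $I$, and thus a function $r(\g)$. Near its graph, $\sin\pi k\neq0$.

Let $Y_a$ be the solution of \eqref{F} which is analytic at the node. As $x\to-\e$ we have $\bar Y-Y_a\sim C_1|x+\e|^k$ on the left, and $Y_+-Y_a\sim C_2(x+\e)^k$ in the upper half-plane, with $C_1,C_2$ real. Therefore $C_2e^{i\pi k}-C_1=\varrho e^{i\Theta}$ for some $\varrho>0$, which gives
$$
C_1\sin\pi k=\varrho\sin(\Theta-\pi k),\qquad C_2\sin\pi k=\varrho\sin\Theta .
$$
The first identity proves (c), and shows that $\bar Y=Y_a$ when \eqref{quant} holds. Since $V_s=p\ne0$, the profile is analytic across the sonic sphere, which we place at $R=1$. From \eqref{NQ} and \eqref{pg} we compute
\begin{equation}\label{FY}
\de_Y(g-wQ'Y)=-NV-2wQ'+O(|Q|).
\end{equation}
At the node, $D_s=wQ'=-2\e/\varpi<0$. Hence $k=-NV/D_s-2$, and (b) follows because the trace of the linearization of $\cX$ there is $-NV$.

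It remains to follow the orbit for $R>1$. By \eqref{quant} we have $C_2<0$. So $\bar Y>Y_+$, that is $D<QY_+<0$, just after the node. Let $V_-<V_+$ be the roots of $Q$. Put $D_+=QY_+$ on $[V_-,V_+]$ and $D_+=0$ for $V\ge V_+$. The orbit enters the region
$$
\mathcal G=\{V>V_-,\ 0<Z<V^2+D_+(V)\},
$$
where increasing $s$ corresponds to the field $-\cX$. This field is tangent to $Z=0$ and to the separatrix, and it points inward on the other two sides. The orbit is bounded, because $-\cX Z<0$ for $V\ge V_+$ and
$$-\cX V=Z(dV-m)+V(1-V)(V+r-1).$$
There is no zero in $\mathcal G$, by \eqref{values}. On $\de\mathcal G$, the zeros of $-\cX$ are the node, which is a source, the saddle, and the sink $(1,0)$. The only nonconstant orbit in $\overline{\mathcal G}$ which tends to the saddle is the separatrix, and it comes from the source. By the Poincar\'e--Bendixson theorem our orbit tends to $(1,0)$. This proves (a). \qed

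\section{The non-radial modes}\label{s5}

We prove Proposition~\ref{modes} for the branch \eqref{quant} with $n$ large. Throughout, $j\ge1$, and constants are independent of $n$, $j$ and $\g\in I$. We write $\vp=\vp_j$ and $\vp^a=\vp_j^a$. A prime now denotes $d/dx$, except in $Q'=dQ/dV$.

With $\chi=\vp_s$ and $q=\chi/\vp$, the homogeneous equation associated with \eqref{lin} becomes
\begin{gather}
\vp'=\mu\chi,\qquad A\chi'=-\beta_1\chi+(L\beta_2+\beta_3)\vp,\label{sys}\\
Aq'=\cR(x,Y,q):=L\beta_2+\beta_3-\beta_1q-A\mu q^2 .\label{ric}
\end{gather}
The coefficients
$$
\mu=-1/p,\qquad\beta_1=\varpi\beta,\qquad\beta_2=\varpi Z,\qquad\beta_3=2\varpi(2-r)V/(\ell Y)
$$
are analytic in $(x,Y)$. Their starred values are positive, and $\beta_{1*}=B$. We may assume that they stay within one percent of these values. We shall solve \eqref{sys} along $Y=\bar Y$ and also along $Y=Y_+$. The solutions of \eqref{ric} associated with $\vp$ and $\vp^a$ are called $q$ and $q^a$. Recall that $q>0$ and $0<\vp\le1$ for $x<-\e$.

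We define
\begin{equation}\label{Lambda}
\nu(\g)^2=\mu_*\beta_{2*}=\frac{V_*^2}{(d-1)p_*^2Y_*},\qquad\Lambda=\nu\sqrt L,\qquad a=\frac{2\e\Lambda}{B}=\frac{\nu\sqrt L}{2n+O(1)} .
\end{equation}
The function $\nu^2$ is rational in $V_*$ and tends to infinity as $\ell\downarrow d$. So it is not constant on any interval. We can therefore fix $\delta\in(0,1/3)$ and a compact subinterval $I'\subset I$ with
\begin{equation}\label{Iprime}
(1+\delta)\max_{I'}\nu<(1-\delta)\max_I\nu .
\end{equation}

\subsection{High angular frequencies}

\begin{lemma}\label{high}
If $n$ is large and $a\ge1+\delta$, then $b_j\ne0$.
\end{lemma}

\begin{proof}
Put $z=x/\e$. On a compact subset of $\{\Re z<0,\ \Im z\ge0\}\setminus\{-1\}$ we have $\Re\tau\ge1/(C\e)$. In that part of $S$, the coefficient in \eqref{eta} is $-B+O(\e+|\eta|)$, so $|\eta|$ changes by a bounded factor along vertical segments. Hence $\bar Y$ continues holomorphically there, and $\bar Y=Y_*+O(\e)$. The function $X=\e\mu_*q/\Lambda$ then satisfies
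$$
(z^2-1)\frac{dX}{dz}=\Lambda\Bigl\{1-\frac2aX-(z^2-1)X^2+o(1)(1+|X|^2)\Bigr\},
$$
where $o(1)\to0$ and $\Lambda\to\infty$ as $n\to\infty$, uniformly in $a\ge1+\delta$.

Let $z_1=(1-a^{-2})^{1/2}$ and $z=-z_1\cosh\zeta$. The quadratic polynomial in braces has the root
$$X_1=(a^{-1}+z_1\sinh\zeta)^{-1},$$
at which its derivative is $-2z_1\sinh\zeta$. So $X_1$ is attracting along any path on which
$$
\Re(-\varrho\,d\zeta)>0,\qquad\text{where }\ \varrho=\frac{z^2-z_1^2}{z^2-1}.
$$
We take the polygon through $\zeta=\zeta_0+\pi$, $\zeta_0+\theta_0$, $\zeta_0-i\theta_0$ and $-i\theta_0$. Here $\zeta_0$ is large, and then $\theta_0<\pi/2$ is close to $\pi/2$. On the first two sides $\varrho$ is close to $1$. On the third side $\Re\varrho\ge z_1^2/2$, since $\varrho\ge z_1^2$ for imaginary $z$. These choices are uniform in $a$, and the path lies in a compact set as above.

On the first side, $X$ is real and positive, and $X_1$ is the only positive root. So $X=X_1+o(1)$ at the end of this side, and this persists along the other two. The endpoint $z=-z_1\cos\theta_0$ lies in $(-1,0)$, and there $|\Im X_1|\ge1/C$. Thus $q$ is not real at this point. If $b_j$ were zero, we would have $q=q^a$, which is real on $(-\e,0)$.
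\end{proof}

\subsection{A formula for the lower frequencies}

\begin{lemma}\label{formula}
Let $L_0$ be large, and let $n$ be large depending on $L_0$. Suppose that $a\le1-\delta$ on $I'$. Then on $I'$ the function $b_j\sin\Theta$ is a positive multiple of
$$
\Im W-\pi\mathfrak r+O(1),
$$
where $\mathfrak r$ is real, $W$ is complex and continuous in $\g$, and the following holds.
\begin{itemize}
\item[(a)] $\mathfrak r$ is positive and comparable to $\e^{-3}L(1+\e L)$.
\item[(b)] If $L<L_0$, then $|W|\le C(L_0)$.
\item[(c)] If $L\ge L_0$, then $W\ne0$ and, for a continuous choice of the argument,
$$
\arg W=\pi\Lambda+O(L^{1/4}),\qquad \log|W|\ge C^{-1}\e L-CL^{1/4}\log(1/\e).
$$
\end{itemize}
Except in \textup{(b)}, the constants do not depend on $L_0$.
\end{lemma}

\begin{proof}
\emph{Step 1: an integrating factor.}
By \eqref{beta} and \eqref{F}, $\beta=NV+wQ'+O(|Q|+|F|)$. Together with \eqref{FY} and $\varpi wQ'=2x$, this gives
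\begin{equation}\label{trace}
\beta_1+F_Y+2x=O(|A|+|F|).
\end{equation}
In particular $\beta_1=2\e(k+1)$ at the node. Along $\bar Y$, the function $F/A=\bar Y'$ solves $d\bar Y'/d\tau=(F_Y-2x)\bar Y'+F_x$, so it is bounded for $\tau\ge T$. Hence $\vartheta=(\beta_1+F_Y+2x)/A$, evaluated along $\bar Y$, is bounded for $\tau\ge T$ and analytic at the node. We set $E=\exp\int_{-\e}^x\vartheta$.

Let $\hat q$ be any solution of \eqref{ric} along $Y_+$, and put
$$
\omega=\hat q-q,\qquad J[\hat q]=\frac{E\vp^2\omega}{A\eta},\qquad K=\cR_Y(x,\bar Y,q).
$$
We expand \eqref{ric} and \eqref{F} around $(\bar Y,q)$. By the choice of $E$ the terms linear in $\omega$ cancel, and we get
\begin{equation}\label{J}
\frac{d}{d\tau}J[\hat q]=\frac{E\vp^2}{A}\Bigl\{K+O\Bigl((L+|q|^2)|\eta|+(1+|q|)|\omega|+\frac{|\omega|^2}{|\eta|}\Bigr)\Bigr\}.
\end{equation}
We define $J^a$ and $K^a$ in the same way, with $(\vp^a,q^a)$ in place of $(\vp,q)$. They satisfy the same identity near the node. We let $\mathfrak r$ be the residue of $E(\vp^a)^2K^a/A^2$ at $x=-\e$.

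\emph{Step 2: the solution issuing from the saddle.}
Let $(\vp_+,\chi_+)$ be the solution of \eqref{sys} along $Y_+$ which is holomorphic at $x=\e$, with $\vp_+(\e)=1$. It exists because the second exponent at the saddle is negative, and it is real for $x>-\e$. Put $q_+=\chi_+/\vp_+$ and $q_1=(L\beta_{2*}+\beta_{3*})/B$. Then $q_+(\e)=(1+O(\e))q_1$, and on $(-\e,\e)$
$$
\cR(x,Y_+,q_1/2)>0,\qquad \cR(x,Y_+,2q_1)\le Bq_1\bigl(a^2-1+O(\e)\bigr)<0 .
$$
As $\Re\tau$ increases from the saddle to the node, we get $q_1/2\le q_+\le2q_1$ on this interval. Hence
\begin{equation}\label{gain}
\vp_+(-\e)>0,\qquad C^{-1}\e L\le-\log\vp_+(-\e)\le C\e L .
\end{equation}
In particular $q_+$ is bounded near the node in $\Im x\geq0$.

In the rest of this step $n$ and $j$ are fixed, and $x\to-\e$. The difference $q_+-q^a$ solves a linear equation with exponent $k+1$ and source $O(|\eta|)$, and $|\eta|$ is comparable to $|x+\e|^k$. So $q_+-q^a=O(|\eta|)$, and \eqref{J} gives
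$$
J^a[q_+]'=E(\vp^a)^2K^a/A^2+O(|x+\e|^{k-2}).
$$
The first term on the right is meromorphic, and real on the real axis. The function $J^a[q_+]$ is real to the right of the node. Integrating over a small upper half-circle, we obtain
\begin{equation}\label{res}
\Im J^a[q_+]\to\pi\mathfrak r\qquad\text{as }x\uparrow-\e .
\end{equation}

\emph{Step 3: the formula.}
Let $\bar L=\max(L,L_0)$ and $\tau_0=\bar L^{1/4}$. Since $a<1$, we have $\e\tau_0\le1$ for large $n$. On $[\tau_0-1,\tau_0]$ we thus have $dq/d\tau\le CL-q^2/(C\tau_0^2)$, and afterwards $dq/d\tau\le CL-Bq/2$. It follows that $q\le C\bar L$ for $\tau\ge\tau_0$.

Let $\tilde q$ solve \eqref{ric} along $Y_+$ for real $\tau\geq\tau_0$, with $\tilde q(\tau_0)=q(\tau_0)$. Then $\omega=\tilde q-q$ satisfies
$$
\frac{d\omega}{d\tau}=-\bigl(\beta_1+A\mu(2q+\omega)\bigr)\omega+O(\bar L^2|\eta|),
$$
with $Aq>0$ and $\Re\mu>0$. For $L_0$ large, a continuity argument yields
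\begin{equation}\label{omega}
|\omega|\le C\bar L^2e^{-0.98B\tau}\le1 .
\end{equation}
By \eqref{eta}, \eqref{omega} and $A\ge\tau^{-2}e^{-2\e\tau}$, the error in \eqref{J} contributes $O(\bar L^4e^{-B\tau/2})$. Since $K$ is real and $J[\tilde q](\tau_0)=0$, we get $\Im J[\tilde q]=O(1)$.

Now define
$$
W=\lim_{\tau\to\infty}\frac{q_+-\tilde q}{A\eta},\qquad b=\lim_{\tau\to\infty}\frac{q-q^a}{A|\eta|}.
$$
The first limit is computed in Step 5. The Wronskian of $\vp$ and $\vp^a$ is asymptotic to a positive multiple of $b_j|x+\e|^{k+1}$, so $b$ is a positive multiple of $b_j$. We insert $q_+-q^a=(q_+-\tilde q)+(\tilde q-q)+(q-q^a)$ in \eqref{res}. As $E$, $\vp$ and $\vp^a$ are real and tend to $1$, we find
$$
\pi\mathfrak r=\Im W+O(1)-b\sin\Theta .
$$
This is the stated formula.

\emph{Step 4: the residue.}
Evaluating all functions at the node, we have
\begin{equation}\label{rr}
4\e^3\mathfrak r=K^a\,(1+\e\vartheta+2\e\mu q^a)+\e(K^a)' .
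\end{equation}
There $A=\cR=0$, $\de_YZ=0$, and $\de_Y\beta=-2(1+1/\ell)V^2/Y^2$. Therefore
$$
K^a=\frac{2\varpi V}{\ell Y^2}\bigl((\ell+1)Vq^a-(2-r)\bigr).
$$
The equation $\cR=0$ and the value of $Y_*$ give
$$
Vq^a=\frac{LV_*^2}{N}+\frac{2-r}{\ell+1}+O(\e L).
$$
The terms $2-r$ cancel, and so $K^a$ is positive and comparable to $L$.

Differentiating \eqref{ric} at the node gives $(q^a)'=O(L+\e L^2)$. Since
$$K^a=L\de_Y\beta_2+\de_Y\beta_3-q^a\de_Y\beta_1-A(q^a)^2\de_Y\mu$$
and $\bar Y'$ is bounded, also $(K^a)'=O(L+\e L^2)$. The first term in \eqref{rr} is thus comparable to $L(1+\e L)$, and the second is smaller by a factor $O(\e)$. This proves (a).

\emph{Step 5: the term $W$.}
Let $\tilde\vp$ be the solution of \eqref{sys} along $Y_+$ associated with $\tilde q$, with $\tilde\vp(\tau_0)=\vp(\tau_0)$. By \eqref{eta} and \eqref{omega}, $\log(\tilde\vp/\vp)$ has a bounded limit at the node. Put $\cW=E\tilde\vp\,(\chi_+-\tilde q\vp_+)/(A\eta)$. Liouville's formula, \eqref{eta} and the definition of $E$ give $d\cW/d\tau=O(|\eta|)\cW$. Hence $W$ exists, and
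\begin{equation}\label{W}
W=\frac{e^{O(1)}}{\vp_+(-\e)}\cdot\frac{\vp\,(\chi_+-q\vp_+)}{A\eta}\bigg|_{\tau=\tau_0},
\end{equation}
where the term $O(1)$ is complex and continuous in $\g$.

By \eqref{ric}, $0<q_+\le CL$ for $x>\e$. If $L<L_0$, we continue $(\vp_+,\chi_+)$ from $-\tau_0$ to $\tau_0$ along a half-circle, and (b) follows from \eqref{gain} and \eqref{W}.

Let now $L\ge L_0$. Put $h=L^{-1/4}$ and $x_0=x(\tau_0)<0$. Then $|x_0|$ is comparable to $h$, and $\e\le Ch^2$. Where $|x|$ is comparable to $h$, equation \eqref{ric} for $X=\mu_*xq_+/\Lambda$ reads
\begin{equation}\label{X}
xX'=\Lambda\bigl\{1-X^2+O(h)(1+|X|^2)\bigr\}.
\end{equation}
Since $X>0$ for $x>\e$, we have $X=1+O(h)$ on $[x_1,|x_0|]$, where $x_1=e^{-\pi}|x_0|$. The root $1$ is also attracting along the spiral $x=x_1e^{(1+i)\theta}$, $0\le\theta\le\pi$, which ends at $x_0$. So $X=1+O(h)$ on the spiral too. Integrating $x\vp_+'/\vp_+=\Lambda(1+O(h))$ along both paths, we obtain
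\begin{equation}\label{turn}
\log\vp_+(x_0)=\log\vp_+(|x_0|)+i\pi\Lambda+O(L^{1/4}).
\end{equation}
Moreover $\Re(q_+-q)\le-1$ at $x_0$. With \eqref{W}, this proves the claim about $\arg W$.

For the modulus, let $q_0(x)$ be the positive root of $A\mu_*q_0^2+Bq_0=L\beta_{2*}$ for $|x|\ge\e$. It is even, and decreasing in $|x|$. For $\e\le|x|\le|x_0|$ and a large constant $C$, the function $\cR$ is positive at $(1-Ch)q_0$ and negative at $(1+Ch)q_0$. On the right, $q_0$ decreases with $\tau$. Starting from the saddle, comparison gives
$$q_+\ge(1-Ch)q_0\qquad\text{on }[\e,|x_0|].$$
On the left, $q_0$ increases with $\tau$. The negative function $\mu_*xq/\Lambda$ satisfies \eqref{X} on $[2x_0,x_0]$, where the root $-1$ attracts as $x$ increases. Hence $q(x_0)=(1+O(h))q_0(x_0)$, and comparison gives
$$q\le(1+Ch)q_0\qquad\text{on }[x_0,-\e].$$
Since $q_0$ is even and $q_0\le C\sqrt{L/A}$, we conclude that
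$$
\log\vp_+(|x_0|)+\log\vp(x_0)=\int_\e^{|x_0|}\mu q_+\,dx-\int_{x_0}^{-\e}\mu q\,dx\ge-Ch\sqrt L\,\log(1/\e).
$$
Together with \eqref{gain}, \eqref{W} and \eqref{turn}, this completes the proof of (c).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{modes}]
As $\nu$ is not constant on $I'$, we can fix $L_0$ so large that, in Lemma~\ref{formula}(c), $\arg W$ covers an interval of length $2\pi$. Then we take $n$ large. Part (a) follows from Lemma~\ref{high}.

For (b), let $j\ge1$. If $a\ge1+\delta$ at some point of $I$, we use Lemma~\ref{high}. Otherwise $a\le1-\delta$ on $I'$, by \eqref{Lambda} and \eqref{Iprime}. There is then a point of $I'$ where $\Im W$ is bounded: any point if $L<L_0$, and a point where $W$ is real if $L\ge L_0$. At that point $b_j\ne0$, because $\mathfrak r\ge\e^{-3}/C$.

For (c), let $j$ be the integer part of $n/\max_I\nu$. Then $a\le1-\delta$, and $\e L$ is comparable to $n$. So $|W|\ge e^{n/C}$, whereas $\mathfrak r\le Cn^6$. Hence $b_j$ has opposite signs at points where $\arg W$ equals $\pi/2$ and $-\pi/2$ modulo $2\pi$.
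\end{proof}

\section{Solvability and regularity across the sonic sphere}\label{s6}

It remains to prove Proposition~\ref{reduction}. We call an operator $P$ on $\Omega$ \emph{admissible} if it has the same lower order terms as $P_{\g_1}$, and its principal part is
$$
a^{ij}\de_{ij}=(c^2\delta_{ij}-v_iv_j)\de_{ij},
$$
where $(c^2,v)$ is smooth on $\overline\Omega$ and within $C^1$-distance $\delta_0$ of the corresponding pair for $\psi_{\g_1}$. For $\lambda\ge0$ we put $P^\lambda=P-2\lambda v\cdot\nabla-\lambda^2$. We denote by $P^{(i)}$ the operator obtained by applying $\de_R^i$ to the coefficients of $P^\lambda$, written in polar coordinates. Let $\zeta(R)$ be a cutoff function which vanishes for $R\le1-2\kappa$ and equals $1$ for $R\ge1-\kappa$, and set
$$
[u]_\sigma=\|\zeta\,\nabla\de_R^\sigma u\|_0 .
$$

\begin{lemma}\label{red}
There are $\kappa,\delta_0,C_0,\sigma_0>0$ such that, if $P$ is admissible, $\lambda\ge0$, $\sigma\ge\sigma_0$, $u\in C^\infty(\overline\Omega)$ and $h=P^\lambda u$, then
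\begin{align}
[u]_\sigma&\le\frac{C_0}{\sigma}\bigl\|\zeta(\de_R^\sigma h-P^{(\sigma)}u)\bigr\|_0+C\bigl(\|h\|_{\sigma-1}+\|u\|_\sigma\bigr),\label{e1}\\
\|u\|_{\sigma+1}&\le C\bigl([u]_\sigma+\|h\|_{\sigma-1}+\|u\|_\sigma\bigr).\label{e2}
\end{align}
Here $C$ depends only on $\sigma$, $\lambda$, and a bound for $\|(c^2,v)\|_{\sigma-1}$.
\end{lemma}

\begin{proof}
We write $\mathcal L$ for any quantity bounded by $C(\|h\|_{\sigma-1}+\|u\|_\sigma)$, and $C_0$ for constants independent of $\sigma$, $\lambda$ and $\kappa$. We take $\delta_0$ small depending on $\kappa$. By Proposition~\ref{branch}(a), $P$ is elliptic for $R\le1-\kappa/2$. So the $H^{\sigma+1}$ norm of $u$ on $\{R\le1-\kappa\}$ is $\mathcal L$, and so are all commutators with $\zeta$ below.

In the layer $1-2\kappa\le R\le1+\kappa$, we split the principal coefficients into radial, mixed and spherical parts $a^{RR}$, $a^{RS}$ and $a^{SS}$. The first two are $O(\kappa)$, and $a^{SS}$ is within $O(\kappa)$ of a positive multiple of the round metric. Furthermore,
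$$
\de_Ra^{RR}\le-1/C_0,\qquad v\cdot y\ge1/C_0,\qquad\text{and}\qquad a^{RR}<0\ \text{ on }\de\Omega .
$$
Let $M_i=\|\zeta(-\Delta_{S^{d-1}})^{i/2}\de_R^{\sigma+1-i}u\|_0$.

We apply $\de_R^{\sigma-1}$ to the equation and solve for the spherical Laplacian. This gives $M_2\le C_0\kappa(M_0+M_1)+\mathcal L$. The inequality $\|\phi'\|^2\le2\|\phi\|\,\|\phi''\|$ in $L^2$ of a half-line, applied to each spherical harmonic, gives $M_1\le C_0\sqrt{(M_0+\mathcal L)M_2}+\mathcal L$. Therefore
\begin{equation}\label{M12}
M_1+M_2\le C_0\sqrt\kappa\,M_0+\mathcal L .
\end{equation}
Replacing $i$ of the radial derivatives by rotation fields, we find in the same way that $M_{i+2}\le C(M_i+M_{i+1})+\mathcal L$. This proves \eqref{e2}.

Now let $U=\zeta\de_R^\sigma u$. For $\sigma>d/2+3$, the terms $P^{(i)}\de_R^{\sigma-i}u$ with $2\le i\le\sigma-1$ have $L^2$ norm $\mathcal L$ in the layer, by Sobolev multiplication. Up to terms of this size,
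$$
P^\lambda U+\sigma\zeta P^{(1)}\de_R^{\sigma-1}u=\zeta(\de_R^\sigma h-P^{(\sigma)}u)=:h_\sigma .
$$
We multiply by $-\de_RU$, integrate with respect to $dR\,d\theta$, and integrate the second order part of $P^\lambda U$ by parts. The boundary integrand is
$$\tfrac12\bigl\{-a^{RR}(\de_RU)^2+a^{SS}(\nabla_\theta U,\nabla_\theta U)\bigr\}\ge0 .$$
The terms $-\sigma(\de_Ra^{RR})(\de_RU)^2$ and $2\lambda(v\cdot y/R)(\de_RU)^2$ are positive. We obtain
$$
\frac{\sigma+\lambda}{C_0}M_0^2\le(C_0\|h_\sigma\|_0+\mathcal L)(M_0+\mathcal L)+C_0(M_0+M_1)^2+C_0(\sigma+\lambda)(M_1+M_2)M_0 .
$$
By \eqref{M12}, the last two terms are absorbed if $\kappa$ is small and $\sigma_0$ is large. This gives \eqref{e1}.
\end{proof}

In particular, with a constant that now depends on $\|(c^2,v)\|_\sigma$,
\begin{equation}\label{apriori}
\|u\|_{\sigma+1}\le C\bigl(\|P^\lambda u\|_\sigma+\|u\|_\sigma\bigr).
\end{equation}

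\begin{lemma}\label{solve}
Let $\sigma_1>\max(\sigma_0+1,k+3)$, and let $P$ be admissible, with $(c^2,v)$ sufficiently close in $H^{\sigma_1}$ to the pair for $\psi_{\g_1}$. For $h\in C^\infty(\overline\Omega)$ and $\xi\in\cH$, the problem $Pu-f\alpha=h$, $\Pi u=\xi$ has a unique solution $(u,\alpha)\in C^\infty(\overline\Omega)\times\cH$. With a constant independent of $P$,
\begin{equation}\label{uniform}
\|u\|_{\sigma+1}+|\alpha|\le C\bigl(\|h\|_\sigma+|\xi|\bigr)\qquad\text{for }\sigma=\sigma_1-1,\ \sigma_1 .
\end{equation}
\end{lemma}

\begin{proof}
If \eqref{uniform} failed, \eqref{apriori} and compactness would give a nonzero solution in $H^{\sigma_1}\times\cH$ of $P_{\g_1}u=f\alpha$, $\Pi u=0$. By Lemma~\ref{green}, its components of degree $j\le j_0$ vanish because $\vp(1)=0$. Those of degree $j>j_0$ vanish because $b_j\ne0$. So \eqref{uniform} holds.

For existence, let $\sigma\ge\sigma_1$, and let $\mathcal D\subset H^{\sigma+1}$ be the completion of $C^\infty(\overline\Omega)$ for the norm $\|u\|_{\sigma+1}+\|Pu\|_\sigma$. By \eqref{apriori}, the operators $P^\lambda:\mathcal D\to H^\sigma$ have closed range and finite dimensional kernel. They depend continuously on $\lambda\geq 0$, so they all have the same index.

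The equation $(P-2v\cdot\nabla\de_t-\de_t^2)U=0$ has principal part $c^2\Delta-(\de_t+v\cdot\nabla)^2$. Since $v\cdot y/R>c$ on $\de\Omega$, all characteristics leave $\Omega$, and no boundary condition is needed. For smooth data $(U,\de_tU)=(0,-h)$, the usual energy estimates give a smooth solution for $t\ge0$. Its $H^{\sigma+2}$ norm grows at most at an exponential rate independent of $h$. For large $\lambda$, its Laplace transform belongs to $H^{\sigma+2}\subset\mathcal D$ and solves $P^\lambda u=h$. Thus $P^\lambda$ is onto for large $\lambda$, and the index is nonnegative.

The operator $(u,\alpha)\mapsto(Pu-f\alpha,\Pi u)$ from $\mathcal D\times\cH$ to $H^\sigma\times\cH$ has the same index, and it is injective by \eqref{uniform}. Hence it is bijective. As $\sigma$ is arbitrary, the solution is smooth.
\end{proof}

By approximation, \eqref{uniform} with $\sigma=\sigma_1-1$ also holds for $u\in H^{\sigma_1+1}$ and $(c^2,v)\in H^{\sigma_1}$.

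\begin{proof}[Proof of Proposition~\ref{reduction}]
We write
$$
\cE_{\g,r}(\psi_\g+u)=P[u]u+\cN[u],
$$
where $P[u]$ has the lower order terms of $P_{\g_1}$ and the pair $(c^2,v)$ of $\psi_\g+u$. This pair and $\cN[u]$ are smooth functions of $(y,u,\nabla u,\g,r)$. For $(\g,r)=(\g_1,r_1)$, the function $\cN$ vanishes to second order at $(u,\nabla u)=0$. Let $\sigma_1$ be large. Starting from $u_0=0$, Lemma~\ref{solve} defines smooth functions $u_i$ by
$$
P[u_i]u_{i+1}=f\alpha_{i+1}-\cN[u_i],\qquad\Pi u_{i+1}=\xi .
$$
Choose $\delta$ small, and then $(\g,r,\xi)$ close to $(\g_1,r_1,0)$. By \eqref{uniform} with $\sigma=\sigma_1$, we have $\|u_i\|_{\sigma_1+1}\le\delta$ for all $i$. By \eqref{uniform} with $\sigma=\sigma_1-1$,
$$
\|u_{i+1}-u_i\|_{\sigma_1}+|\alpha_{i+1}-\alpha_i|\le C\delta\,\|u_i-u_{i-1}\|_{\sigma_1}.
$$
So the sequence converges to a solution of \eqref{reduced}. The same estimate for differences gives uniqueness and Lipschitz dependence.

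To prove smoothness, suppose that the $u_i$ are bounded in $H^\sigma$ for some $\sigma>\sigma_1$. We apply Lemma~\ref{red} to $u_{i+1}$, with $\lambda=0$. The pairs $(c^2,v)$ and the right-hand sides $h$ are bounded in $H^{\sigma-1}$. In $\de_R^\sigma h-P^{(\sigma)}u_{i+1}$, the only derivatives of order $\sigma+1$ are those in $\nabla\de_R^\sigma u_i$. Their coefficients are controlled by the $C^2$ norms of $u_i$ and $u_{i+1}$, which we may assume to be at most $1$. Hence
$$
[u_{i+1}]_\sigma\le\frac{C_1}{\sigma}[u_i]_\sigma+C_\sigma,
$$
where $C_1$ depends neither on $\sigma$ nor on $\sigma_1$. We take $\sigma_1\ge2C_1$ from the start. Then $[u_i]_\sigma$ is bounded, and by \eqref{e2} the $u_i$ are bounded in $H^{\sigma+1}$. By induction, the limit belongs to $C^\infty(\overline\Omega)$.
\end{proof}

\end{document}
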